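\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Elliptic equations degenerating on an arbitrary set of gradients]
{Harnack inequality and $C^{1,\alpha}$ regularity for elliptic equations
degenerating on an arbitrary set of gradients}
\author{Claude}
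\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove H\"older and Harnack estimates for elliptic equations with rough
coefficients which degenerate on a large set of gradients. We only require
that the ellipticity in each direction have a positive average along long,
almost straight curves of gradients running in that direction. This condition
is also necessary if the estimates are to survive small Lipschitz distortions
of the gradient variable. For a closed periodic degeneracy set it says that
the set contains no line. We then show that
$\dist(Du-q,E)^\gamma F(D^2u)=f$ satisfies the sharp $C^{1,\alpha}$ estimate,
uniformly in $q$, exactly when $E$ is porous on lines.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

We study the local regularity of viscosity solutions to equations of the type
\begin{align}\label{lin}
\tr\big(A(x,Du)D^2u\big)=f \quad\text{in } B_1\subset\R^n,
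\end{align}
where $0\le A\le I$, no regularity in $x$ is assumed, and ellipticity is lost
for some values of the gradient. The fully nonlinear model is
\begin{align}\label{model}
\dist(Du-q,E)^\gamma F(D^2u)=f \quad\text{in } B_1,
\end{align}
with a closed set $E\subset\R^n$, a vector $q$, an exponent $\gamma>0$ and a
uniformly elliptic $F$. We ask which degeneracies are compatible with the
H\"older estimate, the Harnack inequality and the $C^{1,\alpha}$ estimate.

For uniformly elliptic equations the first two estimates are due to Krylov and
Safonov \cite{KS}; see \cite{Tr,CC} for viscosity solutions. Equations which
are singular or degenerate at a single gradient were studied by Caffarelli and
Salazar \cite{CS} and by Birindelli and Demengel \cite{BD}. For \eqref{model}
with $E=\{0\}$, Imbert and Silvestre \cite{IS13} obtained the $C^{1,\alpha}$
estimate, and Ara\'ujo, Ricarte and Teixeira \cite{ART} found the optimal
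exponent.

For a bounded degeneracy set, Delarue \cite{De} proved a H\"older estimate by
probabilistic means. Imbert and Silvestre \cite{IS16} established the H\"older
and Harnack estimates when the equation is imposed only for gradients outside
a ball, and Mooney \cite{Mo} gave another proof. The opposite situation, where
the equation is known only for small gradients, was treated by Savin
\cite{Sa}. Banerjee and Verma \cite{BV} used both regimes for the Neumann
problem. Byun, Kim and Oh \cite{BKO} combined them into a H\"older estimate,
valid up to an oblique boundary, which does not depend on the center of the
exceptional ball.

For an unbounded degeneracy set much less is known. Some restriction is
needed: if the set contains the line $p+\R e$, then $p\cdot x+g(e\cdot x)$ is
a solution for every profile $g$. Phan \cite{Ph} recently allowed the union of
a ball and a closed purely $1$-unrectifiable set. Outside the ball such a set
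has measure zero. Byun and Kim \cite{BK} proved a Harnack inequality for
anisotropic operators with a power-type degeneracy on the coordinate
hyperplanes, by a method adapted to that structure. As far as we know, the
question was open even for a periodic array of small balls, and no necessary
and sufficient condition was available.

Our aim is to give such a condition. There are two main results. The first
(Theorems \ref{main} and \ref{char}) says that plane waves are essentially the
only obstruction to the Krylov--Safonov theory. The estimates hold as soon as
$Ae\cdot e$ has a positive average along every long curve of gradients that is
close to a line of direction $e$. Thus it is enough to impose the equation on
a set of gradients of arbitrarily small density, or on a union of disjoint
discs, and the matrix $A$ may even have rank one everywhere. For bounded data
this contains the exceptional sets of \cite{IS16,BKO,Ph}. The condition is
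necessary in three natural senses, made precise in Theorem \ref{char}. The
second result (Theorem \ref{grad}) identifies the sets $E$ for which the
estimate of \cite{IS13,ART} holds for \eqref{model} uniformly in $q$.

As in \cite{BKO}, we seek estimates that are uniform under translations of
the degeneracy. Rescaling a solution moves
and shrinks the exceptional set, so a test function that works at one scale
may be useless at the next. The remedy in \cite{BKO} is to treat all positions
of the exceptional ball at once. Wherever it lies, either paraboloids or cusps
touch the solution with an admissible gradient, and both give the same growth
lemma. We also work with a class that is closed under moving and shrinking the
degeneracy. As test functions, we slide all paraboloids whose slopes fill a long thin tube. If
the solution had a steep valley, their contact gradients would trace an almost
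straight curve, and a definite part of this curve would have to be elliptic.
This excludes steep valleys (Lemma \ref{valley}). The computation is a dual
form of the sliding paraboloid method of Cabr\'e \cite{Ca} and Savin
\cite{Sa}.

There remains a second difficulty. The equation does not see small kinks, so
contact sets may be null and the usual measure estimate is not available. By
compactness we only obtain an $L^\epsilon$ bound for the local infima
$\inf_{B_\rho(x)}u$. We pass from these to $u$ by averaging over many scales
and absorbing the best constant of the whole class, a device in the spirit of
Simon \cite{Si}.

Section \ref{sec2} contains the notation, the statements and some auxiliary
lemmas. The H\"older and Harnack estimates are proved in Section \ref{sec3}.
In Section \ref{sec4} we show that sets porous on lines are removable and
deduce an improvement of flatness. Section \ref{sec5} completes the proofs of
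the two characterizations.

\section{Preliminaries and main results}\label{sec2}

Throughout, $n\ge2$, $B_r(x)$ is an open ball, $B_r=B_r(0)$, and $e$ denotes a
unit vector. For $X$ in the space $S(n)$ of symmetric matrices, $X^\pm\ge0$
are its positive and negative parts. We write $\Var\zeta$ for the pointwise
total variation of a function $\zeta$ on an interval, and $\fint$ for an
average.

Our structural assumptions are as follows. We fix $b\ge0$. A \emph{family}
$\A$ assigns to each $p\in\R^n$ a nonempty set
$\A(p)\subset\{A\in S(n):0\le A\le I\}$. Its ellipticity at $p$ in the
direction $e$ is
\begin{align*}
\sigma(p,e)=\inf_{A\in\A(p)}Ae\cdot e,
\end{align*}
which we always assume to be Borel in $p$. For $C_0\ge0$ we consider
\begin{align}
\mathcal P^-_\A(D^2u,Du)&:=\inf_{A\in\A(Du)}\tr(AD^2u)-b|Du|\le C_0,
\label{super}\\
\mathcal P^+_\A(D^2u,Du)&:=\sup_{A\in\A(Du)}\tr(AD^2u)+b|Du|\ge -C_0.
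\label{sub}
\end{align}
Equation \eqref{lin} corresponds to $\A(p)=\{A(x,p):x\in B_1\}$. A uniformly
elliptic equation imposed only where $Du\notin E$ corresponds to
\begin{align}\label{exc}
\A(p)=\{A:\tfrac\lambda\Lambda I\le A\le I\}\ \text{ for }p\notin E,\qquad
\A(p)=\{0\}\ \text{ for }p\in E.
\end{align}

\begin{defn}\label{def}
Let $\theta\in(0,1)$ and $R>0$. A family $\A$ is
\emph{$(\theta,R)$-elliptic} if
\begin{align*}
\int_0^L\sigma\big(te+\zeta(t),e\big)\,dt\ge\theta L
\end{align*}
for every $e$, every $L\ge R$ and every $\zeta:[0,L]\to\R^n$ with
$\Var\zeta\le\theta L$.
\end{defn}

This is reminiscent of the geometric control condition \cite{BLR}. Almost
straight curves are also used to measure sets in \cite{ACP}. The definition
is invariant under translations of $\A$, so the following estimates are
uniform with respect to them.

\begin{thm}\label{main}
There are $\epsilon,\alpha\in(0,1)$ and $C>0$, depending only on $n$, $\theta$
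and $b$, such that the following holds for every $(\theta,R)$-elliptic family
and every $u\in C(B_1)$.
\begin{enumerate}
\item If $u\ge0$ satisfies \eqref{super} in $B_1$, then
\[
\Big(\fint_{B_{1/2}}u^\epsilon\Big)^{1/\epsilon}
\le C\Big(\inf_{B_{1/2}}u+C_0+R\Big).
\]
\item If $u\ge0$ satisfies \eqref{super} and \eqref{sub} in $B_1$, then
\[
\sup_{B_{1/4}}u\le C\Big(\inf_{B_{1/4}}u+C_0+R\Big).
\]
\item If $u$ satisfies \eqref{super} and \eqref{sub} in $B_1$, then
\[
\norm{u}_{C^\alpha(\overline{B_{1/2}})}
\le C\big(\norm{u}_{L^\infty(B_1)}+C_0+R\big).
\]
\end{enumerate}
\end{thm}

We turn to the converse. A collection of families is said to satisfy the
\emph{Harnack inequality}, respectively the \emph{H\"older estimate}, if (2),
respectively (3), holds for all its members with $R$ replaced by $1$ and with
common constants $C$ and $\alpha>0$. For $\psi:\R^n\to\R^n$ we put
$\A_\psi(p)=\A(p+\psi(p))$. Constant maps $\psi$ give the translates of $\A$.

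\begin{thm}\label{char}
Each statement below is true both for the H\"older estimate and for the
Harnack inequality.
\begin{enumerate}
\item Let $\A$ be arbitrary. The estimate holds for the collection
$\{\A_\psi:\Lip\psi\le\kappa\}$, for some $\kappa>0$, if and only if $\A$ is
$(\theta,R)$-elliptic for some $\theta$ and $R$.
\item Let $\sigma$ be uniformly continuous in $p$, uniformly in $e$. The
estimate holds for the collection of all translates of $\A$ if and only if
there are $R>0$ and $\delta\in(0,1]$ such that
\begin{align}\label{seg}
\max_{0\le t\le R}\sigma(p+te,e)\ge\delta\quad\text{for all }p\text{ and }e.
\end{align}
\item Let $\sigma$ be lower semicontinuous in $p$ and periodic in $p$ with
respect to a lattice of full rank. The estimate holds for $\A$ itself if and
only if there is no pair $(p,e)$ with $\sigma(p+te,e)=0$ for all $t\in\R$.
\end{enumerate}
\end{thm}

For the model equation we assume that $E\ne\emptyset$ is closed, $\gamma>0$,
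$f$ is bounded and continuous, $F(0)=0$, and
\begin{align}\label{ell}
\lambda\tr N\le F(X+N)-F(X)\le\Lambda\tr N\quad\text{for }N\ge0,
\end{align}
where $0<\lambda\le\Lambda$.

\begin{cor}\label{cor}
Solutions of \eqref{model} satisfy
\[
\norm{u}_{C^\alpha(\overline{B_{1/2}})}
\le C\big(\norm{u}_{L^\infty(B_1)}+\norm{f}_{L^\infty(B_1)}+1\big),
\]
with $C$ and $\alpha>0$ independent of $q$, if and only if there are
$R,\delta>0$ such that every segment of length $R$ contains a point at
distance at least $\delta$ from $E$.
\end{cor}

Let $\mathcal F$ be either the class of all operators satisfying \eqref{ell}
and $F(0)=0$, or the subclass of convex ones. Both are compact under locally
uniform convergence and invariant under $F\mapsto tF(\cdot/t)$, $t>0$. There
are $\alpha_0\in(0,1]$ and $C_e>0$, depending on $n,\lambda,\Lambda$, such that
\begin{align}\label{hom}
\norm{h}_{C^{1,\alpha_0}(B_{1/4})}\le C_e\norm{h}_{L^\infty(B_{1/2})}
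\end{align}
whenever $F\in\mathcal F$ and $F(D^2h)=0$ in $B_{1/2}$. In the convex case
$\alpha_0=1$; see \cite[Chapters 5 and 6]{CC}.

Borrowing a term from \cite{Co}, we call $E$ \emph{$\nu$-porous on lines},
where $\nu\in(0,1)$, if every segment, of any length $\ell$, contains a point
at distance at least $\nu\ell$ from $E$. Finite sets are examples. So are
products of central Cantor sets, whose dimension can be arbitrarily close
to $n$.

\begin{thm}\label{grad}
Let $F\in\mathcal F$ and
$\alpha\in(0,\alpha_0)\cap\big(0,\frac1{1+\gamma}\big]$. If $E$ is
$\nu$-porous on lines, then every bounded viscosity solution of \eqref{model}
satisfies
\begin{align}\label{c1a}
\norm{u}_{C^{1,\alpha}(\overline{B_{1/2}})}
\le C\Big(\norm{u}_{L^\infty(B_1)}
+\norm{f}_{L^\infty(B_1)}^{\frac1{1+\gamma}}\Big)
\end{align}
with $C=C(n,\lambda,\Lambda,\gamma,\alpha,\nu)$. Conversely, if \eqref{c1a}
holds for some $\alpha>0$ with $C$ independent of $q$, then $E$ is
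$\nu$-porous on lines for some $\nu$.
\end{thm}

All equations are understood in the following sense; see \cite{CC}.

\begin{defn}
A continuous function $u$ satisfies $G(D^2u,Du)\le f$ if
$G(D^2\phi(x),D\phi(x))\le f(x)$ whenever $\phi\in C^2$ touches $u$ from below
at $x$. The reverse inequality is defined by touching from above, and a
solution satisfies both.
\end{defn}

We need three auxiliary facts. The first is the classical weak Harnack
inequality.

\begin{lem}\label{wh}
Given $\Lambda_*\ge1$ and $\mu\ge0$, there are $\epsilon\in(0,1)$ and $C_*>0$
with the following property. Let $w:B_2\to[0,\infty]$ be lower semicontinuous
and satisfy
\[
\tr(D^2w)^+-\Lambda_*\tr(D^2w)^--\mu|Dw|\le0
\]
in the viscosity sense at the points where it is finite. Then
$\big(\fint_{B_{3/2}}w^\epsilon\big)^{1/\epsilon}\le C_*\inf_{B_{3/2}}w$.
\end{lem}

\begin{proof}
For continuous nonnegative supersolutions in $B_{7/4}$ this is well known; see
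\cite{Tr,KSw} and \cite[Theorem 4.8]{CC}. For $T>0$, the inf-convolutions of
$\min\{w,T\}$ with small parameter are such supersolutions, and they increase
to $\min\{w,T\}$. We conclude by monotone convergence.
\end{proof}

\begin{lem}\label{lusin}
Let $\zeta:[0,L]\to\R^n$ have bounded variation and let $\kappa>0$. There is a
$\kappa$-Lipschitz map $\tilde\zeta:\R\to\R^n$ with
$|\{t\in[0,L]:\zeta(t)\ne\tilde\zeta(t)\}|\le3\kappa^{-1}\Var\zeta$.
\end{lem}

\begin{proof}
Let $m$ be the Stieltjes measure of $t\mapsto\Var(\zeta|_{[0,t]})$, and let
$O$ be the union of the open intervals $I$ with $m(I)>\kappa|I|$. The Vitali
lemma gives $|O|\le3\kappa^{-1}\Var\zeta$. Since
$|\zeta(t)-\zeta(t')|\le m([t,t'])$, the map $\zeta$ is $\kappa$-Lipschitz on
the closed set $[0,L]\setminus O$. Extend it from this set by linear
interpolation.
\end{proof}

The next lemma finds a line on which the gradient of a convex function varies
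little. The bound does not depend on the length of the line.

\begin{lem}\label{slice}
Let $L\ge\ell>0$ and let $W:\R^n\to\R$ be convex with $0\le W\le K$ in
\[
T'=\{te+z:\ |t|<2L,\ z\perp e,\ |z|<2\ell\}.
\]
Then there are $z\perp e$ with $|z|<\ell$ and $\xi:[0,L]\to\R^n$ such that
$\Var\xi\le C(n)K/\ell$, the function $\xi\cdot e$ is nondecreasing, and for
a.e.\ $t\in[0,L]$ the function $W$ is twice differentiable at $z+te$ with
\[
\xi(t)=DW(z+te),\qquad (\xi\cdot e)'(t)=D^2W(z+te)e\cdot e.
\]
\end{lem}

\begin{proof}
Let $T=\{te+z:0<t<L,\ z\perp e,\ |z|<\ell\}$. Take a nonnegative
$\chi\in C_c^\infty(T')$ with $\chi=1$ on $T$,
$|\partial_{ee}\chi|\le CL^{-2}$ and $|\Delta\chi|\le C\ell^{-2}$. The
mollifications $W_\delta$ are convex, so for small $\delta$ integration by
parts against $\chi$ gives
\[
\fint_T\partial_{ee}W_\delta\le\frac{CK}{L^2},\qquad
\fint_T\Delta W_\delta\le\frac{CK}{\ell^2}.
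\]
For $H\ge0$ we have $|He|^2\le(He\cdot e)\tr H$. Hence
$\fint_T|D^2W_\delta\,e|\le CK/(L\ell)$. In other words, the variation
$V_\delta(z)$ of $t\mapsto DW_\delta(z+te)$ on $[0,L]$ has mean at most
$CK/\ell$ over $|z|<\ell$.

By Fatou's lemma, $\liminf_{\delta\to0}V_\delta(z)\le CK/\ell$ for a set of
$z$ of positive measure. By the theorems of Alexandrov and Fubini, we may pick
$z$ in this set so that $W$ is twice differentiable at $z+te$ for a.e.\ $t$.
By Helly's theorem, a subsequence of $DW_\delta(z+te)$ converges for every $t$
to some $\xi(t)$ with $\Var\xi\le CK/\ell$, and $\xi\cdot e$ is nondecreasing.
Since $DW_\delta\to DW$ wherever $W$ is differentiable, $\xi(t)=DW(z+te)$ a.e.
Finally, $t\mapsto W(z+te)$ is a primitive of $\xi\cdot e$, and comparing
second order expansions gives the last identity.
\end{proof}

For uniformly continuous ellipticity it is enough to test straight segments.

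\begin{prop}\label{straight}
Suppose that $\sigma\ge\tilde\sigma\ge0$, where $\tilde\sigma$ satisfies
\eqref{seg}, and that for some $\tau\in(0,R]$ we have
$|\tilde\sigma(p,e)-\tilde\sigma(p',e)|\le\delta/2$ whenever
$|p-p'|\le2\tau$. Then $\A$ is $(\theta,R)$-elliptic with
$\theta=\tau\delta/(8R)$.
\end{prop}

\begin{proof}
Let $L\ge R$ and $\Var\zeta\le\theta L$. The interval $[0,L]$ contains at
least $L/(2R)$ consecutive closed intervals of length $R$. The variation of
$\zeta$ exceeds $\tau$ on at most $\theta L/\tau\le L/(4R)$ of them. Let $I$
be one of the others and let $p$ be a value of $\zeta$ on $I$. There is
$t_*\in I$ with $\tilde\sigma(p+t_*e,e)\ge\delta$. Therefore
$\sigma(te+\zeta(t),e)\ge\delta/2$ for $t\in I$ with $|t-t_*|\le\tau$. The
integral in Definition \ref{def} is thus at least
$\frac L{4R}\cdot\tau\cdot\frac\delta2=\theta L$.
\end{proof}

\begin{rmk}
Consider \eqref{exc} with a Borel set $E\subset B_\rho(q)\cup Z$, where $Z$ is
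purely $1$-unrectifiable. Let $\Var\zeta\le\theta L$. The times at which
$te+\zeta(t)\in B_\rho(q)$ form a set of diameter at most $2\rho+\theta L$. By
Lemma \ref{lusin} with $\kappa=1/2$, the curve agrees with a bi-Lipschitz
curve off a set of measure $6\theta L$, and the latter lies in $Z$ for a null
set of times. Hence $\A$ is $(\theta,8\rho)$-elliptic with
$\theta=\min\{\frac\lambda{2\Lambda},\frac1{28}\}$. This covers the sets in
\cite{IS16,BKO,Ph}.
\end{rmk}

\begin{rmk}
For \eqref{exc} with $E$ closed and periodic, Theorem \ref{char}(3) says that
the estimates hold if and only if $E$ contains no line. For instance, the
equation may be imposed only where some partial derivative of $u$ is within
$\delta$ of an integer. In the plane it may be imposed only on the disjoint
open discs of radius $r\in(\frac{\sqrt3}4,\frac12)$ centered at the unit
triangular lattice. The theorem also applies to the planar rank one family
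\[
\A(p)=\{\omega(p)\otimes\omega(p)\},\qquad
\omega(p)=\big(\cos(p_1+\sin p_2),\ \sin(p_1+\sin p_2)\big),
\]
because $p_1+\sin p_2$ is not constant on any line.
\end{rmk}

\begin{rmk}
Curves cannot be replaced by segments in Definition \ref{def}. Let
$E\subset\R^2$ be a locally finite union of translates of the arcs
$\Gamma_k=\{(s,-\frac{s^2}{2k^3}):|s|\le k\}$, $k\ge2$. Every line meets $E$
in a null set. The method of characteristics gives a smooth solution of
$u_{x_2}+u_{x_1}^2/(2k^3)=0$ in $B_1$ with $u(x_1,0)=\sin kx_1$. It satisfies
$|u|\le2$ and $Du\in\Gamma_k$. So the H\"older estimate fails for the
collection of translates of \eqref{exc}.

On the other hand, we do not characterize the estimates for a single
nonperiodic family, with no uniformity under translations. There
$(\theta,R)$-ellipticity is sufficient but not necessary, as the normalized
infinity Laplacian shows.
\end{rmk}

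\section{Harnack and H\"older estimates for equations that are elliptic only
on average along lines}\label{sec3}

We first record how the class behaves under scaling.

\begin{rmk}\label{scale}
Let $u$ satisfy \eqref{super} for a $(\theta,R)$-elliptic family $\A$, and put
\[
v(x)=\frac{u(x_0+rx)-c}{K},\qquad 0<r\le1,\quad K>0.
\]
Then $v$ satisfies \eqref{super} with right-hand side $r^2C_0/K$ for the
family $\A(Kp/r)$, which is $(\theta,rR/K)$-elliptic. If $u$ satisfies
\eqref{sub}, then $-u$ satisfies \eqref{super} for the $(\theta,R)$-elliptic
family $\A(-p)$. Also, a $(\theta,R)$-elliptic family is
$(\theta,R')$-elliptic for every $R'\ge R$.
\end{rmk}

The following lemma is the only place where Definition \ref{def} enters. It
says that a supersolution has no steep valleys at scales larger than $R$.

\begin{lem}\label{valley}
There is $M=M(n,\theta)\ge36$ with the following property. Let $\A$ be
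$(\theta,R)$-elliptic, let $r\ge R$, and let $u\in C(\overline{B_r})$ satisfy
\eqref{super} in $B_r$. If $C_0+b(|q|+Mr)\le1$, then there is no $e$ such that
\begin{align}\label{val}
u(x)\ge u(0)+q\cdot x+\frac M2(x\cdot e)^2-\frac12|x|^2
\quad\text{for all }x\in\overline{B_r}.
\end{align}
\end{lem}

\begin{proof}
Assume \eqref{val}. Put $v(x)=u(x)-u(0)-q\cdot x+|x|^2$ and
$|x|_M^2=|x|^2+M(x\cdot e)^2$. Then $v(0)=0$ and $v\ge\frac12|x|_M^2$. The
function
\[
W(y)=\max_{x\in\overline{B_r}}\{y\cdot x-v(x)\}
\]
is convex and nonnegative. Its maximizers are the points where a paraboloid
with slope $q+y$ at the origin touches $u$ from below.

Let $\ell=r/6$ and $L=\sqrt M\,\ell\ge R$, and let $T'$ be the tube of Lemma
\ref{slice}. For $y=te+z\in T'$ we have
\[
y\cdot x\le\big(|z|^2+t^2/M\big)^{1/2}|x|_M\le\sqrt8\,\ell\,|x|_M.
\]
It follows that $W\le4\ell^2$ in $T'$. Since $W\ge0$, it also follows that
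every maximizer satisfies $|x|\le2\sqrt8\,\ell<r$.

Let $y\in T'$ be a point where $W$ is twice differentiable. The maximizer is
then $x=DW(y)$. Fix $\delta>0$ and put $Y=D^2W(y)+\delta I>0$, so that
$W(y+h)\le W(y)+x\cdot h+\frac12Yh\cdot h$ for small $h$. For $x'$ near $x$ we
take $h=Y^{-1}(x'-x)$ and obtain
\[
v(x')\ge(y+h)\cdot x'-W(y+h)
\ge v(x)+y\cdot(x'-x)+\tfrac12Y^{-1}(x'-x)\cdot(x'-x).
\]
Thus $u$ is touched from below at $x$ by a quadratic polynomial with gradient
$p=q+y-2x$ and Hessian $Y^{-1}-2I$. Here
$|p-q|\le2L+2\ell+2r\le Mr$, so $C_0+b|p|\le1$. By \eqref{super}, some
$A\in\A(p)$ satisfies $\tr(AY^{-1})\le2n+2$. This implies
$Y^{-1/2}AY^{-1/2}\le(2n+2)I$, that is, $A\le(2n+2)Y$. Letting $\delta\to0$
we arrive at
\begin{align}\label{key}
\sigma\big(q+y-2DW(y),e\big)\le(2n+2)\,D^2W(y)e\cdot e.
\end{align}

Now take $z$ and $\xi$ from Lemma \ref{slice} with $K=4\ell^2$, and set
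$\zeta=q+z-2\xi$. Then $\Var\zeta\le C(n)\ell$, and \eqref{key} gives
\[
\int_0^L\sigma\big(te+\zeta(t),e\big)\,dt
\le(2n+2)\int_0^L(\xi\cdot e)'\,dt\le C(n)\ell.
\]
Since $\ell=L/\sqrt M$, this contradicts Definition \ref{def} as soon as
$\sqrt M>C(n)/\theta$.
\end{proof}

For $\eta>0$, let $\mathcal S(\eta)$ be the set of nonnegative $u\in C(B_2)$
with $\inf_{B_1}u\le1$ which satisfy
$\mathcal P^-_\A(D^2u,Du)\le\eta$ in $B_2$ for some $(\theta,\eta)$-elliptic
family $\A$. The family is allowed to depend on $u$.

Recall that $u_k$ $\Gamma$-converges to $u_*:B_2\to[0,\infty]$ if, for every
$x\in B_2$, we have $\liminf u_k(x_k)\ge u_*(x)$ along all sequences
$x_k\to x$, and $u_k(x_k)\to u_*(x)$ along at least one. Every sequence of
nonnegative functions has a $\Gamma$-convergent subsequence, and the limit is
lower semicontinuous \cite[Chapters 6 and 8]{DM}. We now show that the
degeneracy disappears in the limit $\eta\to0$.

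\begin{lem}\label{limit}
Let $u_k\in\mathcal S(\eta_k)$ with $\eta_k\to0$, and let $u_k$
$\Gamma$-converge to $u_*$. Then $u_*$ satisfies the hypothesis of Lemma
\ref{wh} with $\Lambda_*=nM$ and $\mu=nMb$.
\end{lem}

\begin{proof}
Let $\phi$ touch $u_*$ from below at $x_0$, and write $q=D\phi(x_0)$,
$X=D^2\phi(x_0)$. It suffices to show that the largest eigenvalue of $X$ is at
most $M(\tr X^-+b|q|)$. Otherwise there are $a>\tr X^-+b|q|$ and a unit
eigenvector $e$ whose eigenvalue exceeds $Ma$. Then $X>a(Me\otimes e-I)$.

Let $Q$ be the quadratic polynomial with Hessian $a(Me\otimes e-I)$ which
agrees with $\phi$ to first order at $x_0$. Fix $r>0$ so small that
$b(|q|/a+Mr)<1$ and that $u_*-Q$ has a strict minimum over
$\overline{B_{2r}(x_0)}\subset B_2$ at $x_0$. By $\Gamma$-convergence, minimum
points $x_k$ of $u_k-Q$ over this ball tend to $x_0$.

For large $k$, the function $u_k(x_k+\cdot)/a$ therefore satisfies \eqref{val}
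in $\overline{B_r}$, with the slope $q_k=DQ(x_k)/a\to q/a$. By Remark
\ref{scale}, it satisfies \eqref{super} with right-hand side $\eta_k/a$ for a
$(\theta,\eta_k/a)$-elliptic family. For large $k$ we have $\eta_k/a\le r$ and
$\eta_k/a+b(|q_k|+Mr)\le1$. This contradicts Lemma \ref{valley}.
\end{proof}

From now on $\epsilon$ and $C_*$ are the constants of Lemma \ref{wh} for these
values of $\Lambda_*$ and $\mu$. For $x\in B_1$ and $0<r\le1$ we write
\[
m_r(x)=\inf_{B_r(x)}u.
\]
Compactness controls these local infima. It is essential that the constant
$C_1$ below does not depend on $\rho$.

\begin{lem}\label{coarse}
Let $C_1=(3/2)^nC_*^\epsilon+1$. For every $\rho\in(0,1/2]$ there is $\eta>0$
such that $\fint_{B_1}m_\rho^\epsilon\le C_1$ for all $u\in\mathcal S(\eta)$.
\end{lem}

\begin{proof}
Suppose that this fails for $u_k\in\mathcal S(1/k)$, with local infima
$m_{\rho,k}$. We may assume that $u_k$ $\Gamma$-converges to $u_*$. Then
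$\inf_{\overline{B_1}}u_*\le1$, so Lemmas \ref{limit} and \ref{wh} give
$\fint_{B_{3/2}}u_*^\epsilon\le C_*^\epsilon$. In particular $u_*$ is finite
a.e.\ in $B_{3/2}$.

Cover $\overline{B_1}$ by finitely many balls of radius $\rho/4$ centered in
$\overline{B_1}$, and pick in each a point $z_i$ with $u_*(z_i)<\infty$. There
are $z_{i,k}\to z_i$ with $u_k(z_{i,k})\to u_*(z_i)$. Hence the functions
$m_{\rho,k}$ are uniformly bounded in $B_1$ for large $k$. In the same way,
$\limsup_km_{\rho,k}(x)\le u_*(x)$ for every $x\in B_1$. Fatou's lemma for
uniformly bounded sequences yields
\[
\limsup_{k\to\infty}\fint_{B_1}m_{\rho,k}^\epsilon
\le\fint_{B_1}u_*^\epsilon\le C_1-1,
\]
a contradiction.
\end{proof}

We can now prove the $L^\epsilon$ estimate for $u$ itself.

\begin{thm}\label{Le}
There is $\eta=\eta(n,\theta,b)>0$ such that
$\fint_{B_1}u^\epsilon\le2^{n+1}C_1$ for all $u\in\mathcal S(\eta)$.
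\end{thm}

\begin{proof}
Choose an integer $J$ with $J^{-\epsilon}(C_1+1)\le2^{-n-1}$. Put
$\rho=2^{-J}$ and take $\eta$ from Lemma \ref{coarse}. For $N>0$ define
\[
\Phi_N=\sup\Big\{\fint_{B_1}u^\epsilon:\ u\in\mathcal S(\eta),\
\Lip u\le N\Big\}.
\]
This number is finite, since every such $u$ is at most $1+2N$ in $B_1$.

Fix such a function $u$. For $x\in B_1$, $1\le j\le J$ and $r=2^{-j}$, let
\[
h_j(x)=m_r(x)-m_{2r}(x)+r,\qquad
v(y)=\frac{u(x+ry)-m_{2r}(x)}{h_j(x)}.
\]
Then $v\ge0$ in $B_2$ and $\inf_{B_1}v\le1$. Since $h_j(x)\ge r$, we have
$\Lip v\le N$, and Remark \ref{scale} shows that $v\in\mathcal S(\eta)$. Using
the subadditivity of $t^\epsilon$ and $m_{2r}\le m_\rho$, we get
\begin{align}\label{rec}
\fint_{B_r(x)}u^\epsilon\le m_\rho(x)^\epsilon+\Phi_N\,h_j(x)^\epsilon.
\end{align}
We average \eqref{rec} over $x\in B_1$ and over $j$. As
$|B_r(y)\cap B_1|\ge2^{-n}|B_r|$ for $y\in B_1$, the average of the left-hand
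side is at least $2^{-n}\fint_{B_1}u^\epsilon$. On the right-hand side the sum
of the $h_j$ telescopes, so by concavity
\[
\frac1J\sum_{j=1}^Jh_j^\epsilon
\le\Big(\frac1J\sum_{j=1}^Jh_j\Big)^\epsilon
\le J^{-\epsilon}(m_\rho+1)^\epsilon
\le J^{-\epsilon}(m_\rho^\epsilon+1).
\]
Lemma \ref{coarse} now gives
\[
2^{-n}\fint_{B_1}u^\epsilon\le C_1+J^{-\epsilon}(C_1+1)\Phi_N
\le C_1+2^{-n-1}\Phi_N.
\]
Taking the supremum over $u$, we find $\Phi_N\le2^{n+1}C_1$ for every $N$.

For a general $u\in\mathcal S(\eta)$ and $s\in(0,1)$, consider
\[
u_\delta(x)=\min_{y\in\overline{B_{1+s}}}\{u(y)+|x-y|^2/\delta\}.
\]
This is a nonnegative Lipschitz function, and $u_\delta\le u$ in $B_{2s}$. For
small $\delta$ and $x\in B_{2s}$ the minimum is attained at an interior point
$y$. A test function for $u_\delta$ at $x$ then becomes, after a translation,
a test function for $u$ at $y$ with the same gradient and Hessian. So
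$u_\delta$ satisfies the same inequality as $u$ in $B_{2s}$, and
$u_\delta(s\,\cdot)/\max\{1,\inf_{B_s}u\}\in\mathcal S(\eta)$. We apply the
bound just proved, and let $\delta\to0$ and then $s\to1$.
\end{proof}

The rest of the argument follows the standard route; compare \cite{CC,IS16}.

\begin{proof}[Proof of Theorem \ref{main}]
For (1), apply Theorem \ref{Le} to $u(x/2)/K$ with
$K=\inf_{B_{1/2}}u+(C_0+R)/\eta$. By Remark \ref{scale} we also obtain, for
$r\le1$ and $w\ge0$ satisfying \eqref{super} in $B_r(x_0)$,
\begin{align}\label{whr}
\Big(\fint_{B_{r/2}(x_0)}w^\epsilon\Big)^{1/\epsilon}
\le C\Big(\inf_{B_{r/2}(x_0)}w+r(C_0+R)\Big).
\end{align}

For (2), we divide $u$ by a constant so that $\inf_{B_{1/4}}u+C_0+R=1$. Then
$\int_{B_{1/2}}u^\epsilon\le C$. Let $\beta=n/\epsilon$, and let $x_0$
maximize $(\frac12-|x|)^\beta u(x)$ over $\overline{B_{1/2}}$. Put
$d=\frac12-|x_0|$ and $H=u(x_0)$. It suffices to bound $d^\beta H$, so we may
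assume $d>0$ and $H\ge1$. For $s\in(0,\frac12)$, the function
$w=(1-s)^{-\beta}H-u$ is nonnegative in $B_{sd}(x_0)$, and $w(x_0)\le CsH$.
Thus \eqref{whr} gives
\[
\Big(\fint_{B_{sd/2}(x_0)}w^\epsilon\Big)^{1/\epsilon}\le CsH.
\]
For a small $s=s(n,\theta,b)$ it follows that $w\le H/2$, and hence
$u\ge H/2$, on at least half of $B_{sd/2}(x_0)$. Consequently
$H^\epsilon d^n\le C$, which is the desired bound.

For (3), let $x_0\in\overline{B_{1/2}}$ and $r\le\frac12$, and let $\omega(r)$
be the oscillation of $u$ in $B_r(x_0)$. The functions
$u-\inf_{B_r(x_0)}u$ and $\sup_{B_r(x_0)}u-u$ add up to $\omega(r)$. Applying
\eqref{whr} to both, we get
\[
\omega(r)\le C\big(\omega(r)-\omega(r/2)+r(C_0+R)\big).
\]
Hence $\omega(r/2)\le(1-C^{-1})\omega(r)+r(C_0+R)$, and iteration gives (3).
\end{proof}

\section{Removable sets and improvement of flatness}\label{sec4}

We first extend the cutting lemma of \cite{IS13} from a point to a set which
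is porous on lines.

\begin{lem}\label{cut}
Let $F\in\mathcal F$, and let $E$ be a closed, possibly empty, set such that
every segment of length $\ell\le1$ contains a point at distance at least
$\nu\ell$ from $E$. Suppose that a continuous function $u$ satisfies the
viscosity inequalities for $F(D^2u)=0$ for all test functions whose gradient
at the contact point is not in $E$. Then $F(D^2u)=0$.
\end{lem}

\begin{proof}
By symmetry it is enough to prove $F(D^2u)\le0$. If this fails, then after a
translation there is a quadratic polynomial $Q$, with $q=DQ(0)$, $X=D^2Q$ and
$F(X)>0$, such that $v=u-Q$ vanishes at $0$ and is positive elsewhere in some
$\overline{B_r}$. Let
\[
W(y)=\max_{x\in\overline{B_r}}\{y\cdot x-v(x)\}\ge0.
\]
For small $y$, every maximizer $x$ lies in $B_r$, and there the polynomial
$x'\mapsto Q(x')+y\cdot x'-W(y)$ touches $u$ from below. As $F(X)>0$, its
gradient at $x$ must lie in $E$. Hence
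\[
q+y+X\,DW(y)\in E
\]
at all points $y$ near $0$ where $W$ is differentiable.

Since $F(X)>0$, the matrix $X$ has a unit eigenvector $e$ with eigenvalue
$\mu>0$. Apply Lemma \ref{slice} with $L=\ell$ small, and put
$\Gamma(t)=q+z+te+X\xi(t)$. Then $\Gamma(t)\in E$ for a.e.\ $t$. The map $\xi$
has bounded variation, so it is differentiable at some $t_0\in(0,L)$, and
\[
\Gamma'(t_0)\cdot e=1+\mu\,(\xi\cdot e)'(t_0)\ge1.
\]
The segment $\{\Gamma(t_0)+s\Gamma'(t_0):|s|\le h\}$ thus has length at least
$2h$, while all its points are within $o(h)$ of $E$ as $h\to0$. This
contradicts the assumption on $E$.
\end{proof}

To apply Theorem \ref{main} to \eqref{model}, we introduce the family
\begin{align}\label{AE}
\A^E(p)=\Big\{\min\{1,\dist(p,E)\}^\gamma A:\ \tfrac\lambda\Lambda I\le A\le I
\Big\}.
\end{align}
Its ellipticity is $\frac\lambda\Lambda\min\{1,\dist(p,E)\}^\gamma$, whose
modulus of continuity does not depend on $E$. By \eqref{ell}, a solution of
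\eqref{model} satisfies \eqref{super} and \eqref{sub} for $\A^{E+q}$, with
$b=0$ and $C_0=\norm{f}_{L^\infty}/\Lambda$.

\begin{lem}\label{flat}
Given $\alpha\in(0,\alpha_0)$ and $\nu$, there are $\rho\in(0,\frac14)$ and
$\epsilon_0>0$ with the following property. Let $F\in\mathcal F$, let $E$ be
$\nu$-porous on lines, and let $u$ solve $\dist(Du,E)^\gamma F(D^2u)=f$ in
$B_1$ with $|u|\le1$ and $|f|\le\epsilon_0$. Then there is an affine function
$l$ such that
\[
\norm{u-l}_{L^\infty(B_\rho)}\le\rho^{1+\alpha},\qquad |Dl|\le C_e.
\]
\end{lem}

\begin{proof}
Fix $\rho$ with $C_e\rho^{1+\alpha_0}\le\frac12\rho^{1+\alpha}$. Suppose that
the conclusion fails for $u_k,F_k,E_k,f_k$ with $|f_k|\le1/k$. The families
$\A^{E_k}$ satisfy \eqref{seg} with $R=1/\nu$ and $\delta=\lambda/\Lambda$. By
Proposition \ref{straight} and Theorem \ref{main}, the functions $u_k$ are
equicontinuous in $\overline{B_{1/2}}$.

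Along a subsequence, $u_k\to h$ uniformly in $\overline{B_{1/2}}$ and
$F_k\to F\in\mathcal F$. Moreover, the $1$-Lipschitz functions
$d_k=\min\{1,\dist(\cdot,E_k)\}$ converge locally uniformly to some $d$. Put
$E=\{d=0\}$. Every segment of length $\ell\le1$ contains a point where
$d\ge\nu\ell$, and $\dist(\cdot,E)\ge d$. So $E$ satisfies the assumption of
Lemma \ref{cut}.

Let $\phi$ touch $h$ strictly from below at $x\in B_{1/2}$, with
$D\phi(x)\notin E$. Then $u_k-\phi$ has local minima at points $x_k\to x$, and
$d_k(D\phi(x_k))\ge c>0$ for large $k$. Hence
$F_k(D^2\phi(x_k))\le c^{-\gamma}/k$, and so $F(D^2\phi(x))\le0$. The same
argument applies from above. By Lemma \ref{cut}, $F(D^2h)=0$ in $B_{1/2}$.

Let $l$ be the tangent plane of $h$ at $0$. By \eqref{hom}, $|Dl|\le C_e$ and
$|h-l|\le\frac12\rho^{1+\alpha}$ in $B_\rho$. Thus $l$ has the required
properties for $u_k$ when $k$ is large, a contradiction.
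\end{proof}

\section{Proofs of Theorems \ref{char} and \ref{grad}}\label{sec5}

The necessity statements come from plane waves.

\begin{lem}\label{wave}
Let $\delta>0$ be small and $L\ge1/\delta$. Suppose that
\[
|\{t\in[0,L]:\sigma(p+te,e)>\delta\}|<\delta L
\]
for some $p$ and $e$. Then there are a translate of $\A$, a constant $C_0$ and
a function $u(x)=g(e\cdot x)$ satisfying \eqref{super} and \eqref{sub} in
$\R^n$, where $g$ has a period at most $4\delta^{1/3}$ and
\[
\min g=0,\qquad C_0+1\le16\,\delta^{1/3}\max g.
\]
In particular, a collection which is closed under translations, and which
contains such a family for arbitrarily small $\delta$, satisfies neither the
H\"older estimate nor the Harnack inequality.
\end{lem}

\begin{proof}
Enclose the above set in a relatively open $U\subset[0,L]$ with
$|U|\le\delta L$, and put $\omega=\delta+\mathbf 1_U$. Then
$\sigma(p+te,e)\le\omega(t)$ on $[0,L]$. Let
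\[
S(t)=\int_0^t\omega,\qquad C_0=\delta^{2/3}L,\qquad
P=\frac{S(L)}{C_0}\le2\delta^{1/3}.
\]
Define $\varphi(s)=S^{-1}(C_0s)$ on $[0,P]$, and extend it to an even
$2P$-periodic function. Let $\bar t$ be its mean, and let $g$ be the periodic
function with $g'=\varphi-\bar t$ and $\min g=0$. We use the translate
$\A(\cdot+p+\bar te)$.

Since $U$ is relatively open, $\varphi$ is Lipschitz near each point $s$ with
constant $k(s)=C_0/\omega(\varphi(s))$. Let $\phi$ touch $u$ from below at
$x$, and put $s=e\cdot x$. Then $D\phi(x)=(\varphi(s)-\bar t)e$ and
$D^2\phi(x)\le k(s)\,e\otimes e$. The left-hand side of \eqref{super} is
therefore at most $\sigma(p+\varphi(s)e,e)\,k(s)\le C_0$. The proof of
\eqref{sub} is symmetric. Finally, $\varphi$ increases on $[0,P]$, so
\[
\max g\ge\frac12\int_0^P|\varphi-\bar t|\,ds
=\frac1{2C_0}\int_0^L|t-\bar t|\,\omega(t)\,dt
\ge\frac{\delta L^2}{8C_0}=\frac{\delta^{1/3}L}8,
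\]
while $C_0+1\le2\delta^{2/3}L$.

For small $\delta$ the ball $B_{1/4}$ contains a full period of $u$. There
$\inf u=0$, $\sup u=\max g$ and
$[u]_{C^\alpha}\ge(4\delta^{1/3})^{-\alpha}\max g$. This proves the last
assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{char}]
(1) Let $\A$ be $(\theta,R)$-elliptic and $\Lip\psi\le\theta/3$. If
$\Var\zeta\le\theta L/3$, then the map
$t\mapsto\zeta(t)+\psi(te+\zeta(t))$ has variation at most $\theta L$. Hence
$\A_\psi$ is $(\theta/3,R)$-elliptic, and Theorem \ref{main} applies.

Conversely, suppose that $\A$ is not $(\theta,R)$-elliptic for any $\theta$
and $R$. Given $\kappa$ and $\delta$, choose $\theta$ with
$\theta/\delta+3\theta/\kappa<\delta$. There are $e$, $L\ge1/\delta$ and
$\zeta$ such that
\[
\Var\zeta\le\theta L,\qquad
\int_0^L\sigma(te+\zeta(t),e)\,dt<\theta L.
\]
Let $\tilde\zeta$ be given by Lemma \ref{lusin}, and put
$\psi(p)=\tilde\zeta(p\cdot e)$. Then $\Lip\psi\le\kappa$, and the ellipticity
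of $\A_\psi$ at $te$ in the direction $e$ is $\sigma(te+\tilde\zeta(t),e)$. It
exceeds $\delta$ on a subset of $[0,L]$ of measure at most
$\theta L/\delta+3\theta L/\kappa<\delta L$. The collection
$\{\A_\psi:\Lip\psi\le\kappa\}$ is closed under translations, so both
estimates fail by Lemma \ref{wave}.

(2) If \eqref{seg} holds, apply Proposition \ref{straight} and Theorem
\ref{main}. If it fails for all $R$ and $\delta$, then for each $\delta$ we
have $\sigma(p+te,e)<\delta$ on $[0,1/\delta]$ for some $p$ and $e$, and Lemma
\ref{wave} applies.

(3) Suppose that there is no such pair. The function
\[
\tilde\sigma(p,e)=\inf_{p'\in\R^n}\{\sigma(p',e)+|p-p'|\}\le\sigma(p,e)
\]
is periodic in $p$ and Lipschitz in $(p,e)$, since $\sigma$ is $2$-Lipschitz
in $e$. By lower semicontinuity it vanishes only where $\sigma$ does. If it
failed \eqref{seg} for all $R$ and $\delta$, there would be $p_k$ and $e_k$
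with $\tilde\sigma(p_k+te_k,e_k)<1/k$ for $|t|\le k$. By periodicity we could
take $p_k$ bounded, and a limit point would be an excluded pair. So
Proposition \ref{straight} and Theorem \ref{main} apply.

Conversely, let $\sigma(p+te,e)=0$ for all $t$. For all $K,k>0$ the function
\[
u(x)=p\cdot x+|p|+K\big(1+\sin(k\,e\cdot x)\big)
\]
is nonnegative in $B_1$ and satisfies \eqref{super} and \eqref{sub} with
$C_0=0$. Taking $K=1$ and $k\to\infty$ violates the H\"older estimate. Taking
$k=4\pi$ and $K\to\infty$ violates the Harnack inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Sufficiency follows from Theorem \ref{char}(2) for the family \eqref{AE}. If
the condition fails, then for each $k$ some segment $\{p+te:|t|\le k\}$ lies
within $k^{-2/\gamma}$ of $E$. The function $u=\sin(k\,e\cdot x)$ then solves
\eqref{model} with $q=-p$ and $|f|\le\Lambda$. These functions are not
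equicontinuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{grad}]
Steps 1--3 follow the scheme of \cite{IS13,ART,BKO}. They rely on the fact
that $\nu$-porosity on lines is preserved by translations and dilations.

Step 1. Fix $x_0\in\overline{B_{1/2}}$. Replace $E$ by $E+q$, and $u$ by
$u(x_0+x/2)/K$, where
\[
K=\norm{u}_{L^\infty(B_1)}
+\big(\norm{f}_{L^\infty(B_1)}/\epsilon_0\big)^{\frac1{1+\gamma}}
\]
may be assumed positive. After rescaling $E$ and $F$ accordingly, $u$
satisfies the hypotheses of Lemma \ref{flat}.

Step 2. We construct affine functions $l_k$, starting from $l_0=0$, such that
\begin{align}\label{ind}
\norm{u-l_k}_{L^\infty(B_{\rho^k})}\le\rho^{k(1+\alpha)},\qquad
|Dl_{k+1}-Dl_k|\le C_e\rho^{k\alpha}.
\end{align}
Given $l_k$, the function $v(x)=\rho^{-k(1+\alpha)}(u-l_k)(\rho^kx)$ satisfies
$|v|\le1$ and $\dist(Dv,E_k)^\gamma F_k(D^2v)=f_k$ in $B_1$, where
\[
E_k=\rho^{-k\alpha}(E-Dl_k),\quad
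F_k(X)=\rho^{k(1-\alpha)}F\big(\rho^{k(\alpha-1)}X\big),\quad
f_k(x)=\rho^{k(1-\alpha(1+\gamma))}f(\rho^kx).
\]
The set $E_k$ is $\nu$-porous on lines and $F_k\in\mathcal F$. Also
$|f_k|\le\epsilon_0$, because $\alpha(1+\gamma)\le1$. Lemma \ref{flat} gives
an affine function $l$ for $v$, and we put
$l_{k+1}(x)=l_k(x)+\rho^{k(1+\alpha)}l(\rho^{-k}x)$.

Step 3. By \eqref{ind}, $Dl_k$ converges to some $p$ with
$|Dl_k-p|\le C\rho^{k\alpha}$. Hence $|p|\le C$ and
$|u(x)-u(0)-p\cdot x|\le C|x|^{1+\alpha}$ in $B_1$. Since $x_0$ was arbitrary,
\eqref{c1a} follows.

Step 4. Suppose that $E$ is not $\nu$-porous on lines for any $\nu$. For each
$k>2\pi$ there is a segment $\{p+te:|t|\le\ell\}$ which lies within
$k^{-1/\gamma}\ell$ of $E$. The function $u=\frac\ell k\sin(k\,e\cdot x)$
solves \eqref{model} with $q=-p$ and $|f|\le\Lambda\ell^{1+\gamma}$. The
right-hand side of \eqref{c1a} is then at most $C\ell$, whereas
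$[Du]_{C^\alpha(B_{1/2})}\ge2\ell(k/\pi)^\alpha$. Letting $k\to\infty$, we see
that \eqref{c1a} cannot hold uniformly in $q$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss,
\emph{Differentiability of Lipschitz functions, structure of null sets, and
other problems}, Proceedings of the ICM 2010, Vol. III, 1379--1394.

\bibitem{ART} D. J. Ara\'ujo, G. Ricarte and E. V. Teixeira, \emph{Geometric
gradient estimates for solutions to degenerate elliptic equations}, Calc. Var.
Partial Differential Equations \textbf{53} (2015), 605--625.

\bibitem{BV} A. Banerjee and R. B. Verma, \emph{$C^{1,\alpha}$ regularity for
degenerate fully nonlinear elliptic equations with Neumann boundary
conditions}, Potential Anal. \textbf{57} (2022), 327--365.

\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch, \emph{Sharp sufficient
conditions for the observation, control, and stabilization of waves from the
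boundary}, SIAM J. Control Optim. \textbf{30} (1992), 1024--1065.

\bibitem{BD} I. Birindelli and F. Demengel, \emph{Comparison principle and
Liouville type results for singular fully nonlinear operators}, Ann. Fac. Sci.
Toulouse Math. \textbf{13} (2004), 261--287.

\bibitem{BK} S.-S. Byun and H. Kim, \emph{Harnack inequality for anisotropic
fully nonlinear equations with nonstandard growth}, arXiv:2604.07783 (2026).

\bibitem{BKO} S.-S. Byun, H. Kim and J. Oh, \emph{$C^{1,\alpha}$ regularity
for degenerate fully nonlinear elliptic equations with oblique boundary
conditions on $C^1$ domains}, arXiv preprint (2024).

\bibitem{Ca} X. Cabr\'e, \emph{Nondivergent elliptic equations on manifolds
with nonnegative curvature}, Comm. Pure Appl. Math. \textbf{50} (1997),
623--665.

\bibitem{CC} L. A. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic
equations}, Amer. Math. Soc. Colloq. Publ. 43, 1995.

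\bibitem{CS} L. Caffarelli and J. Salazar, \emph{Solutions of fully nonlinear
elliptic equations with patches of zero gradient: existence, regularity and
convexity of level curves}, Trans. Amer. Math. Soc. \textbf{354} (2002),
3095--3115.

\bibitem{Co} A. Cohen, \emph{Fractal uncertainty in higher dimensions}, Ann.
of Math. (2) \textbf{202} (2025).

\bibitem{DM} G. Dal Maso, \emph{An introduction to $\Gamma$-convergence},
Birkh\"auser, 1993.

\bibitem{De} F. Delarue, \emph{Krylov and Safonov estimates for degenerate
quasilinear elliptic PDEs}, J. Differential Equations \textbf{248} (2010),
924--951.

\bibitem{IS13} C. Imbert and L. Silvestre, \emph{$C^{1,\alpha}$ regularity of
solutions of some degenerate fully non-linear elliptic equations}, Adv. Math.
\textbf{233} (2013), 196--206.

\bibitem{IS16} C. Imbert and L. Silvestre, \emph{Estimates on elliptic
equations that hold only where the gradient is large}, J. Eur. Math. Soc.
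\textbf{18} (2016), 1321--1338.

\bibitem{KSw} S. Koike and A. \'Swi\k{e}ch, \emph{Weak Harnack inequality for
fully nonlinear uniformly elliptic PDE with unbounded ingredients}, J. Math.
Soc. Japan \textbf{61} (2009), 723--755.

\bibitem{KS} N. V. Krylov and M. V. Safonov, \emph{A property of the solutions
of parabolic equations with measurable coefficients}, Izv. Akad. Nauk SSSR
Ser. Mat. \textbf{44} (1980), 161--175.

\bibitem{Mo} C. Mooney, \emph{Harnack inequality for degenerate and singular
elliptic operators with unbalanced degeneracy}, J. Differential Equations
\textbf{258} (2015), 1577--1591.

\bibitem{Ph} T. Phan, \emph{Estimates on fully nonlinear elliptic equations
with unrectifiable exceptional gradient sets}, arXiv:2610.12430 (2026).

\bibitem{Sa} O. Savin, \emph{Small perturbation solutions for elliptic
equations}, Comm. Partial Differential Equations \textbf{32} (2007), 557--578.

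\bibitem{Si} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var.
Partial Differential Equations \textbf{5} (1997), 391--407.

\bibitem{Tr} N. S. Trudinger, \emph{Comparison principles and pointwise
estimates for viscosity solutions of nonlinear elliptic equations}, Rev. Mat.
Iberoamericana \textbf{4} (1988), 453--468.

\end{thebibliography}

\end{document}
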